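# The ribbon genus of a knot can exceed its slice genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a knot in $S^3$ that bounds a smooth surface of genus $16$ in $B^4$ but no ribbon surface of genus at most $16$. This disproves the higher-genus slice–ribbon conjecture. The gap between the two genera can grow linearly in the genus. Our lower bound holds for all locally flat homotopy-ribbon surfaces, orientable or not. The higher-genus form of the Davis–Naik equivariant slice–ribbon conjecture also fails, for every period.

## 1. Introduction

A *surface for* a knot $K\subset S^3$ is a compact connected surface properly embedded in $B^4$ with boundary $K$. A smooth surface is *ribbon* if the radius is a Morse function on it with no interior local maxima. The slice genus $g_4(K)$ is the least genus of a smooth orientable surface for $K$, and the ribbon genus $g_r(K)$ is the least genus of a ribbon one.

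Fox [Fo] asked whether $g_4(K)=0$ implies $g_r(K)=0$. The *higher-genus slice–ribbon conjecture* asserts that $g_4(K)=g_r(K)$ for every knot. It is recorded as open, with computational evidence consistent with it, in [DHJM, §2.2.2].

**Previous work.** Fox's question has a positive answer for several families, such as two-bridge knots [Li]. Obstructions specific to ribbon disks or ribbon surfaces were developed by Casson and Gordon [CG1, CG2], Miyazaki [Mi], Friedl [Fr], and Gilmer and Livingston [GL]. None has been shown to separate slice from ribbon. A prominent candidate arising from them, the $(2,1)$-cable of the figure-eight knot, turned out not to be smoothly slice [DKMPS].

Davis and Naik [DN] conjectured that equivariantly slice periodic knots are equivariantly ribbon. They found polynomial conditions that appeared to distinguish the two notions, but Cha [Ch] proved that both classes have the same Murasugi polynomials.

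To our knowledge, no knot with $g_4\ne g_r$ was known. A preprint of Kawauchi [Ka] asserts that there is none. The later literature treats the question as open, and Theorem 1 contradicts that assertion.

**Results.** A locally flat surface $F$ for $K$ is *homotopy ribbon* if $\pi_1(S^3- K)\to\pi_1(B^4- F)$ is onto. Let $g_\pi(K)$ be the minimum of $b_1(F)/2$ over all such surfaces, orientable or not. Ribbon surfaces are homotopy ribbon, so $g_\pi\le g_r$.

**Theorem 1.**

(a) *There is a knot $K$ with $g_4(K)\le16<g_\pi(K)$. In particular $g_r(K)\ge 17$.*

(b) *For every $k\ge1$ there is a knot $K_k$ with*
$$g_4(K_k)\le600k,\qquad g_r(K_k)\ge g_\pi(K_k)>600k+\frac{k}{16}.$$

The upper bounds are realized smoothly in the standard $4$-ball, and the lower bounds are topological. So the conjecture fails in both categories.

**Corollary 2.**

(a) *Every minimal-genus smooth orientable surface for $K_k$ in Morse position has more than $k/16$ local maxima.*

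(b) *The ribbon genus is not a concordance invariant.*

(c) *The least first Betti number of a nonorientable ribbon surface can exceed that of a smooth nonorientable surface by an arbitrarily large amount.*

**Corollary 3.** *Let $p\ge2$, and give the connected sum of $p$ copies of $K_k$ its natural symmetry of period $p$. This knot bounds a smooth orientable surface of genus $600pk$ invariant under the linear action on $B^4$. For any smooth extension of the action to $B^4$, every invariant orientable ribbon surface has genus greater than $600pk+pk/16$.*

We do not settle the genus-zero questions of Fox and of Davis and Naik. Our knots are very large, and we do not compute their genera exactly.

**The idea.** We join a tangle to its mirror image along the attaching circle of a Mazur manifold. The resulting link bounds an efficient surface in that manifold, whose double is $S^4$. The $1$-handle supplies an element $s$ that conjugates the tangle to its mirror, and the $2$-handle imposes an equation
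$$s^2=bsa.$$
Here $a$ and $b$ come from the knot group, but $s$ need not.

Signatures and a homology count force an equally efficient homotopy-ribbon surface to have such an element $s$ in a certain finite quotient of its group. This time $s$ must come from the knot group. We then find a representation over $\mathbb F_7$ at which the derivative of the equation with respect to $s$ vanishes. There the group has less cohomology than Poincaré duality requires.

The doubling argument is Mazur's [Ma]. The use of companion knots with large signatures follows [Gi, Lit, COT]. Inserting a knot and its mirror at the two ends of an annulus is an idea used by Cochran and Davis [CD].

## 2. Group-theoretic data

Fix integers $j\ge8$ and $k\ge1$, and put
$$n=k(3j+8),\qquad g=2jk,\qquad\text{so that}\quad n-g=k(j+8).$$

Let $L=\langle x_1,\dots,x_j\mid x_i^2\rangle$ and $H=L*L*L$. Let $\Phi$ be the free product of $n$ groups of order two. Divide its generators into $k$ *blocks*. Each block consists of

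- three sets of $j$ generators, which define embeddings $\iota_1,\iota_2,\iota_3\colon L\to\Phi$;
- eight further generators $y_1,\dots,y_4,y_1',\dots,y_4'$.

We omit the block from the notation. In each block put
$$b=y_1y_2y_3y_4,\qquad a=y_4'y_3'y_2'y_1',$$
and define $h_0,h_1\colon H\to\Phi$ on the three free factors by
$$h_0=(\iota_1,\ a\iota_1a^{-1},\ \iota_3),\qquad h_1=(\iota_3,\ \iota_2,\ b\iota_2b^{-1}).\tag{1}$$

A *parity* on a group $G$ is a surjection $G\to\mathbb Z/2$. Its kernel is written $G^+$. The generators of $L$, $H$ and $\Phi$ are declared odd. For a group with parity, define
$$G_0=G^+,\qquad G_i=[G_{i-1},G_{i-1}]\,G_{i-1}^{\,p_i},\qquad (p_1,p_2,p_3,p_4)=(3,3,7,\lambda),$$
where $\lambda$ is a fixed prime with
$$\lambda>2\,|\Phi/\Phi_3|.\tag{2}$$
Put $q=63\lambda$. If $G$ is finitely generated, then $G^+/G_4$ is a finite solvable group of exponent dividing $q$. Parity-preserving homomorphisms respect the series.

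For a knot $K$, let $\mathcal O(K)$ be its group modulo the squares of all meridians, with meridians odd. Then $\mathcal O(K)^+$ is the fundamental group of the double branched cover.

## 3. The knots and their slice surfaces

### 3.1. A ribbon knot

Let $T$ be the $(2,q)$ torus knot, and let $R$ be the connected sum of $n-1$ copies of $T\,\#-T$. Its double branched cover is a connected sum of lens spaces, and
$$\mathcal O(R)^+\ \text{ is the free product of $2n-2$ copies of }\mathbb Z/q.\tag{3}$$

Since $T$ has two bridges, $R$ bounds a ribbon disk with $n$ minima and $n-1$ bands. Let $\kappa_1,\dots,\kappa_{n-1}$ be small circles linking the bands, contained in disjoint small balls. Everything chosen below avoids these balls.

The group of the ribbon disk is $\pi_1(S^3-R)/\langle\!\langle\kappa_1,\dots,\kappa_{n-1}\rangle\!\rangle$, and it is generated by $n$ meridians [GS, §6.2]. Lift these to meridians of $R$. They define a parity-preserving homomorphism $\phi\colon\Phi\to\mathcal O(R)$ such that
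$$\Phi\to\mathcal O(R)/\langle\!\langle\kappa_1,\dots,\kappa_{n-1}\rangle\!\rangle\ \text{ is onto.}\tag{4}$$

### 3.2. Handles

Fix disjoint segments $\sigma_1,\dots,\sigma_j$ in the interior of a diameter of $D^2$. Let $B$ be a $3$-ball with three disjoint copies $\Delta_1,\Delta_2,\Delta_3$ of $D^2$ in its boundary. Push the interiors of the $3j$ segments into $B$. This sweeps out disjoint half-disks and produces a trivial tangle $\tau_0$.

A based loop that crosses just one half-disk, once, is a meridian, well defined up to inversion. These meridians identify $\pi_1(B-\tau_0)$, modulo squares of meridians, with $H$. The three free factors correspond to the three disks $\Delta_\nu$.

For each block, attach an orientable $1$-handle $B\times[0,1]$ to $B^4$, with feet $B^0,B^1\subset S^3-R$. Join each foot to the base point by a path. Outside $R$ and the feet, choose disjoint arcs
$$\gamma_1\text{ from }\Delta_1^0\text{ to }\Delta_2^0,\qquad \gamma_2\text{ from }\Delta_2^1\text{ to }\Delta_3^1,\qquad \gamma_3\text{ from }\Delta_3^0\text{ to }\Delta_1^1,$$
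with endpoints at the centres of the disks. Using the base paths, each arc determines an element of $\mathcal O(R)$, which we may prescribe. Choose these elements to be $\phi(a)^{-1}$, $\phi(b)^{-1}$ and $1$ respectively.

Thicken the arcs to tubes $\gamma_\nu\times D^2$. Together with the three cylinders $\Delta_\nu\times[0,1]$ they form a solid torus $S^1\times D^2$, which we parametrize compatibly with the segments $\sigma_i$. Attach a $2$-handle along it. Doing this for all blocks, disjointly, gives a $4$-manifold $\mathcal M$.

**Lemma 4.** *The double of $\mathcal M$ is diffeomorphic to $S^4$.*

*Proof.* Each attaching circle reads $s\,s^{-1}s^{-1}$ in the generator $s$ of its own $1$-handle. In the handle decomposition of $\mathcal M\times I$, the attaching circles lie in a $4$-manifold, where homotopic links are isotopic. So all the handles cancel and $\mathcal M\times I\cong B^5$. Its boundary is the double. ∎

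In $S^3$, the copies of $\tau_0$ in the feet and the arcs $\gamma_\nu\times\partial\sigma_i$ form a link $\mathcal L_0$ with $3jk$ components. Each component bounds a disk made of a rectangle $\gamma_\nu\times\sigma_i$ and two half-disks. These disks are disjoint from each other and from $R$.

The link $\mathcal L_0$ also bounds a surface in the handles. For each block, take $\tau_0\times[0,1]$ in the $1$-handle and the $2j$ disks $D^2\times\partial\sigma_i$ in the $2$-handle. For each $i$ we get two disks joined by three strips. This connected surface has Euler characteristic $-1$ and three boundary circles, so it is a pair of pants. Orient these $jk$ pairs of pants, and hence $\mathcal L_0$.

Join each component of $\mathcal L_0$ to $R$ by an orientation-compatible band that otherwise misses the feet, the base paths and the spanning disks in $S^3$. Call the resulting knot $R_0$. Shrinking the disks and bands is an isotopy from $R_0$ to $R$, which identifies $\mathcal O(R_0)$ with $\mathcal O(R)$.

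Under this identification, loops missing the disks and bands keep their classes. A loop passing once through one disk becomes the meridian of $R$ reached by following the corresponding band. By choosing the core of the band, we can make this any prescribed meridian.

Choose the bands so that the loop through the $i$-th disk along $\gamma_\nu$, based through the initial end of $\gamma_\nu$, is $\phi\iota_\nu(x_i)$. Basing this loop through the terminal end instead changes its class from $x$ to $[\gamma_\nu]^{-1}x[\gamma_\nu]$. Comparing with (1), we find that
$$\text{the feet $B^0$ and $B^1$ induce the maps }\ \phi h_0,\ \phi h_1\colon H\to\mathcal O(R).\tag{5}$$

### 3.3. Infection

To *infect* along an unknotted curve $\eta$ by a knot $J$, replace a tubular neighbourhood of $\eta$ by the exterior $E_J$. The meridian of $J$ is glued to the longitude of $\eta$, and the longitude of $J$ to the meridian of $\eta$. Infecting a $3$-ball along the components of an unlink gives a $3$-ball again.

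Let $J$ be the twist knot with Seifert matrix $\begin{pmatrix}-1&1\\0&-q^2\end{pmatrix}$. Its Alexander polynomial is
$$\Delta_J(t)=q^2(t-1)^2+t\equiv t\pmod q.\tag{6}$$
If $\omega^q=1$ and $\omega\ne1$, then $|1-\omega|\ge4/q$. The Levine–Tristram form at $\omega$ has negative diagonal entries and determinant $|1-\omega|^2(q^2|1-\omega|^2-1)>0$. Hence
$$\sigma_J(\omega)=-2,\qquad\Delta_J(\omega)\ne0.\tag{7}$$

For each element of the finite group $H^+/H_4$, choose a representative $w\in H^+$ and a curve $\eta_w\subset B-\tau_0$ representing it. After crossing changes among these curves, we may assume they form an unlink in $B$.

List the curves $\kappa_i$ and all pairs (block, $w$) in a single finite sequence, indexed by $t=1,2,\dots$. Given a positive integer $N$, let $J_t$ be the connected sum of $N^t$ copies of $J$.

- If the $t$-th item is $\kappa_i$, infect along $\kappa_i$ by $J_t$.
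- If it is (block, $w$), infect that block's copy of $B$ along $\eta_w$ by $J_t$.

In each block this turns $\tau_0$ into a tangle $\tau$, which we use in **both** feet. The feet have opposite orientations. So in $S^3$ the two copies of $\eta_w$ are infected by mirror-image knots.

Let $K=K(j,k,N)$ be the knot obtained from $R_0$ in this way.

**Proposition 5.** *For every $N$, the knot $K$ bounds a smooth orientable surface of genus $g=2jk$ in $B^4$.*

*Proof.* The knot $K$ is a band sum, using $3jk$ bands, of a knot $R'$ and a link $\mathcal L$. The knot $R'$ is obtained from $R$ by tying knots in its ribbon bands, so it is still ribbon. The link $\mathcal L$ is obtained from $\mathcal L_0$ by replacing $\tau_0$ with $\tau$. It still bounds $jk$ disjoint pairs of pants in the handles of $\mathcal M$, now built from $\tau\times[0,1]$.

Since $R'$ misses the attaching regions, it lies in $\partial\mathcal M$. In the double of $\mathcal M$, it bounds a smooth disk in the $0$-handle of the *second* copy. This disk misses the pairs of pants in the first copy.

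Remove a smaller concentric open ball from the $0$-handle of the first copy. By Lemma 4, what remains is a standard $4$-ball. Extend the disk and the pairs of pants radially to its boundary, attach the $3jk$ bands there, and push the interior in. After rounding corners, we have a connected oriented surface for $K$ with Euler characteristic $1-jk-3jk=1-2g$. ∎

## 4. Constraints on a homotopy-ribbon surface

For a group $\Gamma$ with parity and a finite-dimensional representation $V$ of $\Gamma^+$, write
$$z(V)=\dim Z^1(\Gamma^+;V)=\dim H^1(\Gamma^+;V)+\dim V-\dim H^0(\Gamma^+;V).$$
Here $Z^1$ is the space of cocycles, the maps $\xi$ with $\xi(xy)=\xi(x)+x\xi(y)$.

**Proposition 6.** *Let $N$ be sufficiently large, and let $0\le\delta\le k$. Suppose $K(j,k,N)$ has a homotopy-ribbon surface $F$ with $b_1(F)\le2(g+\delta)$. Let $\Gamma$ be $\pi_1(B^4-F)$ modulo squares of meridians, with meridians odd. Then:*

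**(A1)** *There is a parity-preserving surjection $\Phi\to\Gamma/\Gamma_4$.*

**(A2)** *For every block and every $w\in H^+$, the images of $h_0(w)$ and $h_1(w)$ generate conjugate subgroups of $\Gamma/\Gamma_4$.*

**(A3)** *If $1\le i\le4$ and $V$ is a $d$-dimensional representation of $\Gamma^+/\Gamma_{i-1}$ over $\mathbb F_{p_i}$, then*
$$z(V)+z(V^*)\ge2(n-1-g-\delta)\,d.$$

**(A4)** *The cup products of classes in $H^1(\Gamma^+;\mathbb F_3)$ span a space of dimension at most $2z(\mathbb F_3)-2(n-1-g-\delta)$.*

We use two standard facts about the invariant $\rho(Y,\alpha)$ of a closed oriented $3$-manifold with a $d$-dimensional unitary representation of finite image.

- If $Y=\partial X$ and $\alpha$ extends over $X$ with finite image, then $\rho(Y,\alpha)=d\operatorname{sign}X-\operatorname{sign}_\alpha X$ [APS]. The boundary may be disconnected, and $X$ may be a topological manifold [Wa, §14B].
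- For zero surgery $S^3_0(J)$ and the character sending the meridian to a root of unity $\omega$, the invariant equals $\sigma_J(\omega)$ up to a universal sign [CG1, §3]. Here $\sigma_J(1)=0$.

*Proof of Proposition 6.* The surface $F$ has a normal bundle [FQ, §9.3]. Let $X$ be the double cover of $B^4$ branched over $F$, and let $Y=\partial X$. Then $X$ is oriented, $\pi_1X=\Gamma^+$, $\chi(X)=1+b_1(F)$, and $\pi_1Y\to\pi_1X$ is onto. Put $P=\Gamma/\Gamma_4$.

**Step 1: the surjection $\mathcal O(K)\to P$ factors through $\mathcal O(R)$.** By van Kampen's theorem, $\mathcal O(R)$ is the quotient of $\mathcal O(K)$ obtained by abelianizing the groups of the inserted knot exteriors.

All infection curves are even, so the image $S$ of any one of these groups lies in $P^+$. Thus $S$ is solvable of exponent dividing $q$. The group $S'/S''$ is a quotient of the Alexander module of the companion, and by (6) multiplication by $q$ on that module is onto. Hence $S'=S''$, and $S$ is abelian.

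**Step 2: duality.** Let $V$ be a $d$-dimensional representation of $\Gamma^+$ over any field. Surjectivity on $\pi_1$ gives $H^0(X,Y;V)=H^1(X,Y;V)=0$, and likewise for $V^*$. By duality, $H^3(X;V)=H^4(X;V)=0$. The Euler characteristic then gives
$$\dim H^2(X;V)=b_1(F)\,d+z(V).\tag{8}$$

Let $r(V)$ be the dimension of the kernel of $H^2(X;V)\to H^2(Y;V)$. Combine the exact sequence
$$0\to H^1(X;V)\to H^1(Y;V)\to H^2(X,Y;V)\to H^2(X;V)\to H^2(Y;V)$$
with $H^2(X,Y;V)\cong H^2(X;V^*)^*$ and (8). This yields
$$r(V)=b_1(F)\,d+z(V)+z(V^*)-\dim Z^1(\pi_1Y;V).$$

Now let $V$ be as in (A3). The group $V\rtimes(\Gamma^+/\Gamma_{i-1})$ has exponent dividing $q$. So any assignment of vectors to the $2n-2$ generators in (3) defines a cocycle on $\mathcal O(R)^+$. Pulling back shows that $\dim Z^1(\pi_1Y;V)\ge(2n-2)d$. Therefore
$$0\le r(V)\le z(V)+z(V^*)-2(n-1-g-\delta)\,d,\tag{9}$$
which proves (A3).

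By Step 1, the restriction to $Y$ of any class in $H^1(X;\mathbb F_3)$ is pulled back from the group (3). Products of degree-one classes vanish in the mod $3$ cohomology of that group. Since $H^2(\Gamma^+;\mathbb F_3)$ injects into $H^2(X;\mathbb F_3)$, the span in (A4) has dimension at most $r(\mathbb F_3)$. So (9) proves (A4).

**Step 3: signatures.** Let $\alpha$ be an irreducible unitary representation of $P$, of dimension $d$. By Step 1, it is one of the finitely many irreducible representations of $\mathcal O(R)/\mathcal O(R)_4$. In this step, *bounded* means bounded independently of $N$, $F$, $\delta$ and $\alpha$.

Let $Y_0$ be the double branched cover of $R_0$. Each infection curve has two lifts to $Y_0$, and $Y$ is obtained by replacing a neighbourhood of each lift $c$ with the exterior of its companion $J_c$. Let $Y^\circ\subset Y_0$ be the exterior of all the lifts. It does not depend on $N$.

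On $E_{J_c}$, the representation $\alpha$ is a sum of characters sending the meridian to $q$-th roots of unity. These are not roots of $\Delta_{J_c}$, so $H^1(E_{J_c},\partial E_{J_c};\alpha)=0$. Hence $H^1(Y;\alpha)$ injects into $H^1(Y^\circ;\alpha)$. It follows that $z(\alpha)$ is bounded, and by (8) so is $\dim H^2(X;\alpha)$. Also $b_2(X)=b_1(F)$, because $Y$ is a rational homology sphere. Thus $\rho(Y,\alpha)$ is bounded.

Next we have the usual satellite formula
$$\rho(Y,\alpha)=\rho(Y_0,\alpha)+\sum_c\rho(S^3_0(J_c),\alpha).$$
To see this, glue each $S_0^3(J_c)\times I$ to $Y_0\times I$, identifying the surgery solid torus with a neighbourhood of $c$ in the top boundary. This gives a cobordism from $Y_0\sqcup\bigsqcup_cS^3_0(J_c)$ to $Y$, over which $\alpha$ extends. The core of each surgery torus is a retract of $S^3_0(J_c)$, compatibly with $\alpha$. By Mayer–Vietoris, all second homology of the cobordism, twisted or not, comes from its boundary. So both of its signatures vanish.

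Define integers $d_t$, with $|d_t|\le d$, by
$$d_t=\operatorname{rk}(1-\alpha(\kappa_i))\qquad\text{or}\qquad d_t=\operatorname{rk}(1-\alpha\phi h_0(w))-\operatorname{rk}(1-\alpha\phi h_1(w)),$$
according to the type of the $t$-th item. The two lifts of a curve are conjugate in $P$. So (5), (7) and the satellite formula give
$$\rho(Y,\alpha)-\rho(Y_0,\alpha)=4\sum_{t\ge1}\pm\, d_tN^t.$$
The left side and the integers $d_t$ are bounded. For sufficiently large $N$, every $d_t$ is therefore zero. This holds for all irreducible representations of $P$, hence for all representations.

In particular each $\kappa_i$ is trivial in $P$, and (4) gives (A1).

Finally, let $x,x'\in P$ be the images of $h_0(w),h_1(w)$ for a chosen representative $w$. Their fixed subspaces have equal dimension in every complex representation. By Frobenius reciprocity, $P/\langle x\rangle$ and $P/\langle x'\rangle$ have the same permutation character. Thus $x$ and $x'$ have the same order, and $x$ fixes a coset of $\langle x'\rangle$. So the two cyclic subgroups are conjugate. Both maps $H\to P$ kill $H_4$, so this holds for every $w\in H^+$, proving (A2). ∎

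## 5. The algebraic obstruction

**Proposition 7.** *Let $\delta\ge0$, and let $\Gamma$ be a finitely generated group with parity satisfying (A1)–(A4). Then there are integers $\beta_0,\beta_1\ge0$ with*
$$\beta_0\le\frac{2k+\delta}{j-1},\qquad\beta_1<\frac{3(4k+\delta)}{2(j-2)},\qquad k\le8\delta+17(\beta_0+\beta_1).$$

The proof occupies this section. Put $Q=\Gamma/\Gamma_3$. Its order is $2D$ with $D$ odd, and $2|Q|<\lambda$ by (A1) and (2). We use the same symbols for elements of $\Phi$ and their images.

Applying (A2) to the first two free factors of $H$ shows:
$$\text{for }w\in L^+,\ \text{ the elements }\iota_1(w),\iota_2(w),\iota_3(w)\text{ generate conjugate subgroups of }Q.\tag{10}$$
So in each block the three maps $L\to Q$ have a common kernel $\mathcal N\subset L^+$. Put $\Lambda=L/\mathcal N$, and identify it with $\iota_1(L)\subset Q$.

Call a block *good* if there is $s\in Q$ such that the following hold in $Q$:
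$$s^2=bsa,\qquad\iota_3=s\,\iota_1s^{-1},\qquad\iota_2=(sa)\,\iota_1(sa)^{-1}.\tag{11}$$
Otherwise call it *bad*. Let $\beta_0$ count the bad blocks with $|\Lambda|=2$, and let $\beta_1$ count the other bad blocks. Put
$$\beta=\beta_0+\beta_1,\qquad\theta=\delta+2\beta.$$

### 5.1. The bound on $\beta_1$

Let $A=\Gamma_3/\Gamma_4$, an $\mathbb F_\lambda[Q]$-module. Fix a block. Every nontrivial torsion element of $L$ is odd, so $L^+$ and $\mathcal N$ are free. By Euler characteristic, the $\Lambda$-module $U=H_1(\mathcal N;\mathbb F_\lambda)$ has
$$\dim U=1+|\Lambda|(j-2)/2.$$
Each $\iota_\nu$ induces a linear map $u_\nu\colon U\to A$, with $u_\nu(xv)=\iota_\nu(x)u_\nu(v)$ for $x\in L$. Put $U_1=u_1(U)$.

**Lemma 8.** *There are $s\in Q$ and $c\in\mathbb F_\lambda^\times$ with*
$$u_3=c\,s\,u_1,\qquad u_2=c\,sa\,u_1,\qquad b\,u_2=c\,s\,u_3.$$
*If the block is bad, some nonidentity element of $Q$ acts on $U_1$ as a scalar.*

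*Proof.* Define $f_0,f_1\colon U^3\to A$ by
$$f_0(v)=u_1v_1+a\,u_1v_2+u_3v_3,\qquad f_1(v)=u_3v_1+u_2v_2+b\,u_2v_3.$$
Apply (A2) to elements of $\mathcal N*\mathcal N*\mathcal N$. For each $v\in U^3$, there is $s\in Q$ such that $f_1(v)$ and $sf_0(v)$ span the same subspace. In particular $\ker f_0=\ker f_1$.

We claim that the quadratic map $v\mapsto f_1(v)\wedge sf_0(v)$ vanishes identically for some $s$. If not, choose a nonzero coordinate polynomial of this map for each $s$. Their product is a nonzero polynomial of degree $2|Q|<\lambda$ vanishing at every point of a vector space over $\mathbb F_\lambda$. This is impossible.

For this $s$, the rule $sf_0(v)\mapsto f_1(v)$ is a well-defined injective linear map on the image of $sf_0$. It sends every vector to a multiple of itself, so it is a nonzero scalar $c$. This proves the three equations.

The equations show that $s^{-2}bsa$ acts on $U_1$ as the scalar $c$. By equivariance, for every $x\in L$ the elements
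$$(s\,\iota_1(x))^{-1}\iota_3(x)\,s\qquad\text{and}\qquad(sa\,\iota_1(x))^{-1}\iota_2(x)\,sa$$
fix $U_1$ pointwise. If all these elements equal $1$, then (11) holds and the block is good. ∎

Let $M\subset A$ be the $Q$-submodule generated by $U_1$. By Lemma 8 it contains $u_2(U)$ and $u_3(U)$. Put $e=[Q:\Lambda]$. Since $\Lambda$ preserves $U_1$,
$$\dim M\le e\dim U_1\le e\dim U=e+(j-2)D.\tag{12}$$

**Lemma 9.** *If the block is bad and $|\Lambda|>2$, then $\dim M\le e+(j-2)D/3$.*

*Proof.* Let $\gamma\ne1$ act on $U_1$ as a scalar. If $\gamma\notin\Lambda$, the setwise stabilizer of $U_1$ properly contains $\Lambda$. The index is odd, hence at least $3$. So $\dim M\le e\dim U/3$, which suffices.

Suppose $\gamma\in\Lambda$. Passing to a power, we may assume it has prime order $p$. If $p=2$, then all involutions of $\Lambda$ act on $U_1$ by the same scalar $\pm1$, since they are conjugate by Sylow's theorem. The nontrivial odd-order group $\Lambda^+$ then acts trivially. So we may assume $p$ is odd.

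The preimage of $\langle\gamma\rangle$ in $L$ lies in $L^+$. It is free, of rank $r=1+(\dim U-1)/p$. Choose a basis $t_1,\dots,t_r$ for it with $t_2,\dots,t_r\in\mathcal N$. Then $t_1^p,t_2,\dots,t_r$ generate $U$ as a $\langle\gamma\rangle$-module. Since $\gamma$ acts on the quotient $U_1$ as a scalar,
$$\dim U_1\le r\le1+|\Lambda|(j-2)/6.$$
Multiplying by $e$ gives the claim. ∎

Let $\mathcal K=\ker(\Phi\to Q)$, a free group of rank $1+(n-2)D$. By (A1), the map $H_1(\mathcal K;\mathbb F_\lambda)\to A$ is onto.

The regular representation $V=\mathbb F_\lambda[Q^+]$ is self-dual, and Shapiro's lemma gives $z(V)=\dim A+D-1$. So (A3) gives
$$\dim A\ge1+(n-2-g-\delta)D.$$
The kernel of $H_1(\mathcal K;\mathbb F_\lambda)\to A$ therefore has dimension at most $(g+\delta)D$.

By the Kurosh subgroup theorem, $\mathcal K$ has a free product decomposition containing $e$ conjugates of $\iota_\nu(\mathcal N)$ for each block and each $\nu$. So the blocks contribute independent summands of $H_1(\mathcal K;\mathbb F_\lambda)$. The summand of a block has dimension $3(e+(j-2)D)$ and maps into that block's module $M$.

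By (12), the kernel on each summand has dimension greater than $2(j-2)D$. By Lemma 9, on $\beta_1$ of them it has dimension greater than $\frac83(j-2)D$. Hence
$$2(j-2)k+\tfrac23(j-2)\beta_1<2jk+\delta.$$
This is the required bound on $\beta_1$.

### 5.2. Cocycles on one block

Let $W$ be a representation of $Q$ over $\mathbb F_3$ or $\mathbb F_7$, and fix a block. Assume:

- every generator of the block has a $(-1)$-eigenspace of dimension $d$;
- all the generators $\iota_\nu(x_i)$ act as the same involution $m$.

A cocycle on the free factor of $\Phi$ generated by the block is an arbitrary choice of a vector in the $(-1)$-eigenspace of each generator. Call these *block cocycles*. Let $Z$ be the subspace of those that come from $Z^1(Q;W)$.

**Lemma 10.** *We have $\dim Z\le(j+10)d$. If $|\Lambda|=2$, then $\dim Z\le11d$.*

*Proof.* Suppose $\xi\in Z^1(Q;W)$ vanishes on $\iota_1(L)$. The associated homomorphism $Q\to W\rtimes GL(W)$ kills $\iota_1(L^+)$. By (10) it also kills $\iota_2(L^+)$ and $\iota_3(L^+)$. So $\xi(\iota_2x_i)$ and $\xi(\iota_3x_i)$ are independent of $i$.

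Thus an element of $Z$ is determined by its values on the $j$ generators of $\iota_1(L)$, on $\iota_2x_1$ and $\iota_3x_1$, and on the eight generators $y_i,y_i'$.

If $|\Lambda|=2$, the generators of the block have at most $11$ distinct images in $Q$. ∎

Now suppose the block is good. Assume also that $s$ acts trivially on $W$, that $b$ acts as a scalar $\omega$, and that $a$ acts as $\omega^{-1}$. Apply a cocycle $\xi$ to (11), and write $v=\xi(s)$. We obtain
$$\begin{aligned}(2-\omega)\,v&=\xi(b)+\omega\,\xi(a),\\ \xi(\iota_3x_i)&=\xi(\iota_1x_i)+(1-m)v,\\ \xi(\iota_2x_i)&=\omega^{-1}\xi(\iota_1x_i)+(1-m)\big(v+\xi(a)\big).\end{aligned}\tag{13}$$
Let $\widehat Z\supset Z$ be the space of block cocycles that satisfy (13) for some $v\in W$.

**Lemma 11.** *If $\omega\ne2$, then $\dim\widehat Z\le(j+8)d$. If $\omega=2$, then $\dim\widehat Z\le(j+9)d-\dim W$.*

*Proof.* If $\omega\ne2$, the values of $\xi$ on the $j+8$ generators $\iota_1x_i,y_i,y_i'$ determine $v$, and hence all of $\xi$.

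If $\omega=2$, then $\xi$ is determined by those values and the vector $(1-m)v$, which lies in a space of dimension $d$. The first equation becomes $\xi(b)+2\xi(a)=0$. This imposes $\dim W$ independent conditions on the values. Indeed, given $u\in W$, the choice $\xi(y_i)=(y_i-1)u$ and $\xi(y_i')=0$ gives $\xi(b)+2\xi(a)=(b-1)u=u$. ∎

### 5.3. The bound on $\beta_0$

Take $W=\mathbb F_3^-$, the one-dimensional representation on which odd elements act as $-1$. Put
$$\mathcal Z=Z^1(\Gamma;\mathbb F_3^-)=Z^1(Q;\mathbb F_3^-).$$
By (A1), evaluation on the generators of $\Phi$ embeds $\mathcal Z$ in $\mathbb F_3^n$. Also $H^1(\Gamma;\mathbb F_3)=0$, because $Q$ is generated by involutions. Shapiro's lemma and (A3) now give
$$\dim\mathcal Z=z(\mathbb F_3)+1\ge n-g-\delta=k(j+8)-\delta.\tag{14}$$
Lemma 10 gives $\dim\mathcal Z\le k(j+10)-(j-1)\beta_0$. Together these prove the bound on $\beta_0$.

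In a good block, $s$ is even because $s^2=bsa$. So Lemma 11 applies with $\omega=1$. Let $\mathcal E\subset\mathbb F_3^n$ be the direct sum of the spaces $\widehat Z$ for the good blocks and $Z$ for the bad blocks. Then $\mathcal Z\subset\mathcal E$ and $\dim\mathcal E\le n-g+2\beta$. From (14) and (A4) we conclude:
$$\dim\mathcal E/\mathcal Z\le\theta,\qquad\dim\operatorname{span}\{u\smile v: u,v\in H^1(\Gamma^+;\mathbb F_3)\}\le2\theta.\tag{15}$$

### 5.4. A map to the Heisenberg group

Let $E^+=\mathbb F_3^2\times\mathbb F_3$, with multiplication
$$(v,t)(v',t')=(v+v',\ t+t'+\det(v,v')).$$
Let $E=E^+\rtimes\langle m\rangle$, where the involution $m$ acts by $(v,t)\mapsto(-v,t)$. The element $\zeta=(0,-1)$ is central in $E$. The odd involutions of $E$ are exactly the elements $m_v=(v,0)m$. For the standard basis $e_1,e_2$ and $\epsilon\in\mathbb F_3$, direct multiplication gives
$$m_0\;m_{\epsilon e_1}\;m_{\epsilon(e_1+e_2)}\;m_{\epsilon e_2}=\zeta^{\epsilon^2}.\tag{16}$$

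**Lemma 12.** *There is a parity-preserving homomorphism $Q\to E$ with these properties. It sends every $\iota_\nu(x_i)$ to $m$. In each block it sends $(b,a)$ to $(1,1)$ or to $(\zeta,\zeta^{-1})$. The second case occurs for at least $k-\beta-6\theta$ good blocks.*

*Proof.* Take a variable $\epsilon\in\mathbb F_3$ for each good block. Define $\xi_1,\xi_2\in\mathbb F_3^n$ as follows. On both $(y_1,\dots,y_4)$ and $(y'_1,\dots,y'_4)$ in a good block, set
$$\xi_1=\epsilon\,(0,1,1,0),\qquad\xi_2=\epsilon\,(0,0,1,1).$$
Set all other values to zero. As cocycles on $\Phi$, both vanish on every $a$ and $b$. They satisfy (13) with $v=0$, so they lie in $\mathcal E$.

Choose a linear projection $\mathrm{pr}\colon\mathcal E\to\mathcal Z$, and impose the conditions
$$\xi_1,\xi_2\in\mathcal Z,\qquad\mathrm{pr}(\xi_1)|_{\Gamma^+}\smile\mathrm{pr}(\xi_2)|_{\Gamma^+}=0.$$
By (15), these amount to at most $2\theta$ linear and $2\theta$ quadratic homogeneous equations in the $k-\beta$ variables. Their degrees sum to at most $6\theta$.

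Choose a solution with as many nonzero coordinates as possible. We claim it has at most $6\theta$ zero coordinates. Otherwise, fix its nonzero coordinates and let the others vary. The number of free variables then exceeds the sum of the degrees. By the Chevalley–Warning theorem, the number of solutions is divisible by $3$. So there is a second solution, and it has more nonzero coordinates, a contradiction.

The pair $(\xi_1,\xi_2)$ defines a homomorphism $\Gamma\to\mathbb F_3^2\rtimes\langle m\rangle=E/\langle\zeta\rangle$. The obstruction to lifting it to $E$ lies in $H^2(\Gamma;\mathbb F_3)$. Its restriction to $\Gamma^+$ is
$$\pm(\xi_1\smile\xi_2-\xi_2\smile\xi_1)=0.$$
Restriction to a subgroup of index two is injective in mod $3$ cohomology, so a lift exists. It kills $\Gamma_2$, and hence factors through $Q$.

Each generator $x$ of $\Phi$ maps to an odd involution, which must be $m_{(\xi_1(x),\,\xi_2(x))}$. The lemma now follows from (16). ∎

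### 5.5. The final count

Let $\ell$ be the number of good blocks with $b\mapsto\zeta$ in Lemma 12. In every good block $s$ maps to $1\in E$, since there the equation $s^2=bsa$ reads $s^2=s$.

The element $2$ has order three in $\mathbb F_7^\times$. Let $V$ be the representation of $E^+$ over $\mathbb F_7$ induced from the character $\zeta\mapsto2$ of $\langle\zeta\rangle$, and let $d=\dim V$. Put
$$W=\operatorname{Ind}_{E^+}^EV,\qquad W'=\operatorname{Ind}_{E^+}^EV^*.$$
Both have dimension $2d$. An odd involution interchanges the two summands of the induced representation, so its $(-1)$-eigenspace has dimension $d$. The element $\zeta$ acts as $2$ on $W$ and as $4$ on $W'$.

Pull these representations back to $\Gamma$. Since $\Gamma_2$ acts trivially, every cocycle vanishes on $\Gamma_3$ and comes from $Q$. By (A1), it is determined by its restrictions to the blocks.

By Lemmas 10 and 11, each bad block contributes at most $(j+10)d$ dimensions and each good block at most $(j+8)d$. For $W$, the $\ell$ distinguished blocks have $\omega=2$ and contribute at most $(j+7)d$ each. Therefore
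$$\dim Z^1(\Gamma;W)+\dim Z^1(\Gamma;W')\le\big(2(n-g)+4\beta-\ell\big)d.$$
On the other hand, Shapiro's lemma and (A3) with $i=3$ give
$$\dim Z^1(\Gamma;W)+\dim Z^1(\Gamma;W')=z(V)+z(V^*)+2d\ge2(n-g-\delta)d.$$

Hence $\ell\le2\delta+4\beta=2\theta$. Since $\ell\ge k-\beta-6\theta$, we obtain
$$k\le\beta+8\theta=8\delta+17\beta.$$
This completes the proof of Proposition 7. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Take $K(j,k,N)$ with $N$ large enough for Proposition 6. Proposition 5 gives $g_4\le2jk$. If $g_\pi\le2jk+\delta$ with $0\le\delta\le k$, then the inequalities of Proposition 7 hold.

(a) Take $j=8$, $k=1$ and $\delta=0$. Then $\beta_0\le2/7$ and $\beta_1<1$, so both vanish. The last inequality reads $1\le0$, a contradiction.

(b) Take $j=300$ and $\delta=k/16$. Then
$$k\le8\delta+17\cdot\frac{8k+\frac52\delta}{298}<0.5\,k+0.47\,k,$$
again a contradiction. ∎

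**Proof of Corollary 2.** (a) Suppose a smooth orientable surface $F$ has $r$ local maxima. Building its exterior inward from $S^3$ shows that its group is generated by the knot group and $r$ further meridians. Attach $r$ tubes to $F$, identifying each of these with a meridian from the knot group or its inverse. The new surface is homotopy ribbon. Hence $g_\pi(K_k)\le\operatorname{genus}(F)+r$.

(b) Take a minimal-genus surface for $K_k$, with $r$ local maxima. Arrange its critical points so that, moving inward, the maxima come first, then the saddles, then the minima. Order the saddles so that the first $r$ fuse the new circles with $K_k$. The knot at the next level is concordant to $K_k$, and it bounds a ribbon surface of genus $g_4(K_k)<g_r(K_k)$.

(c) Adding a standard projective plane to the surface of Proposition 5 gives a nonorientable surface with $b_1=1200k+1$. Every ribbon surface for $K_k$ has $b_1>1200k+k/8$. ∎

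**Proof of Corollary 3.** The periodic knot is the preimage of $K_k$ in the $p$-fold cover of $S^3$ branched over a meridian of $K_k$. Branch $B^4$ over a slightly pushed-in meridian disk, which meets the surface of Proposition 5 once. That surface lifts to a surface of genus $600pk$, invariant under the linear action.

Now take any smooth extension of the action and an invariant orientable ribbon surface $F$. By Smith theory, the action is free away from a fixed disk. The quotient is a contractible manifold with boundary $S^3$, hence homeomorphic to $B^4$; see [DN, §1] and [FQ].

The action on $F$ preserves orientation and has isolated fixed points. Their number $f$ is at least one, because the knot links its axis once. The quotient $\bar F$ is a locally flat surface for $K_k$.

The map $\pi_1(B^4-F)\to\pi_1\big((B^4-F)/(\mathbb Z/p)\big)$ is onto, since loops based at the image of a fixed point lift to loops. So $\bar F$ is homotopy ribbon. By the Riemann–Hurwitz formula,
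$$\operatorname{genus}(F)=p\cdot\operatorname{genus}(\bar F)+\tfrac12(p-1)(f-1)\ge p\,g_\pi(K_k),$$
and Theorem 1(b) finishes the proof. ∎
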